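# From Gauss to Tracy–Widom: longest monotone subsequences in permutations with a given number of inversions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\sigma_{n,m}$ be uniform among the permutations of $[n]$ with exactly $m$ inversions. Bevan and Threlfall [BT] study it as an analogue of the Erdős–Rényi graph and find the thresholds for fixed patterns. They ask what happens for larger $m$. In particular, they ask how long the longest decreasing subsequence is, and how $\sigma_{n,m}$ relates to the Mallows measure $\mathbb P_q(\sigma)\propto q^{\mathrm{inv}(\sigma)}$.

Write LIS and LDS for the lengths of the longest increasing and decreasing subsequences. The best previous results concern $\mathbb P_q$.

* For $q=1$, LIS has GUE Tracy–Widom fluctuations (Baik, Deift and Johansson [BDJ]).
* For fixed $q<1$, LIS is asymptotically Gaussian (Basu and Bhatnagar [BB]).
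* For $q\to1$, LIS obeys a law of large numbers. This is due to Mueller and Starr [MS] when $n(1-q)$ converges, and to Bhatnagar and Peled [BP] when $n(1-q)\to\infty$, in which case $\mathrm{LIS}\sim n\sqrt{1-q}$.
* Bhatnagar and Peled also proved $\operatorname{Var}\mathrm{LIS}\le n-1$, and asked for the true variance and the limit law. They found the order of LDS and conjectured its constant.

To my knowledge, the fluctuations between the two extreme cases were open; see [BD] for a recent account of non-uniform models. We determine the whole transition, for both $\mathbb P_q$ and $\sigma_{n,m}$.

**Parameters.** Put $q=e^{-\varepsilon}$ and $\beta=n\varepsilon$. Define $\theta\in(-\pi^2,\infty)$ and $N$ by
$$\cosh(\sqrt\theta/2)=e^{\beta/2},\qquad N=\sqrt{n\theta/(4\beta)},$$
with $N=\sqrt n$ if $\beta=0$. For $\sigma_{n,m}$, choose $q$ so that
$$m=\mathbb E_q\,\mathrm{inv}=\sum_{j=1}^n\Big(\frac1{e^{\varepsilon}-1}-\frac j{e^{\varepsilon j}-1}\Big).$$
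If $n\ll m\ll n^2$, then $\varepsilon\sim n/m$. If $m/\binom n2\to\alpha\in(0,1)$, then $\beta$ converges to the solution of $\alpha=2\int_0^1\big(\frac1\beta-\frac x{e^{\beta x}-1}\big)dx$. This solution is $0$ exactly when $\alpha=\frac12$.

**The limit laws.** Let $\mathcal L$ be the directed landscape [DOV]. The length $|\gamma|_{\mathcal L}$ of a continuous $\gamma:[0,1]\to\mathbb R$ is the infimum, over partitions of $[0,1]$, of $\sum_i\mathcal L(\gamma(t_{i-1}),t_{i-1};\gamma(t_i),t_i)$. Define
$$\chi_\theta=\sup_{\gamma(0)=\gamma(1)=0}\Big\{|\gamma|_{\mathcal L}-\theta\int_0^1\gamma(t)^2\,dt\Big\}.$$
Thus $\chi_0=\mathcal L(0,0;0,1)$ is GUE Tracy–Widom.

**Theorem A.** *Consider $\mathbb P_q$ with $\beta$ tending to a finite limit, or $\sigma_{n,m}$ with $m/\binom n2\to\alpha\in(0,1)$. Let $\theta_\infty=\lim\theta$. Then*
$$\frac{\mathrm{LIS}-2N}{N^{1/3}}\Rightarrow\chi_{\theta_\infty}.$$
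*For $\theta\neq0$, the law of $\chi_\theta$ is not an affine image of the law of $\chi_0$.*

So the GUE Tracy–Widom law occurs only at inversion density $\frac12$. By reversal, Theorem A also gives the limit law of LDS in this range.

**Theorem B.** *The limit $\kappa^2=4^{-1/3}\lim_{\theta\to\infty}\theta^{-1/6}\operatorname{Var}\chi_\theta$ exists in $(0,\infty)$. If $\varepsilon\to0$ and $n\varepsilon\to\infty$, then LIS is asymptotically normal under $\mathbb P_q$, and*
$$\operatorname{Var}_q\mathrm{LIS}\sim\kappa^2\,n(1-q)^{2/3}.$$
*If $n\ll m\ll n^2$, then*
$$\frac{\mathrm{LIS}(\sigma_{n,m})-\mathbb E_q\mathrm{LIS}}{\kappa\, n^{5/6}m^{-1/3}}\Rightarrow\mathcal N(0,1).$$

**Theorem C.** *If $n\varepsilon\to\infty$ and $\varepsilon\log^2n\to0$, then $\sqrt{1-q}\,\mathrm{LDS}\to\pi$ in $\mathbb P_q$-probability. If $n\log^2n\ll m\ll n^2$, then $\mathrm{LDS}(\sigma_{n,m})/\sqrt{m/n}\to\pi$ in probability.*

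Theorem C proves the conjecture in [BP, Remark 1.6]. With Theorem A, it answers the question of [BT] on LDS for $n\log^2 n\ll m\le(1-c)\binom n2$. We do not treat LIS for $m=O(n)$, or the fluctuations of LDS for $m=o(n^2)$.

**Method.** We sandwich a Mallows permutation between two Poisson processes with nearly equal, inhomogeneous intensities. A longest chain strays about $N^{-1/3}$ from the diagonal. There the intensity changes by a factor $1+O(N^{-2/3})$, which changes the length by order $N^{1/3}$. This is the size of the fluctuations, so the inhomogeneity survives in the limit.

## 2. Tools

The constants $c,C>0$ may change from line to line. "With overwhelming probability" (w.o.p.) means with probability $1-O(n^{-A})$ for every $A$.

**Mallows permutations** [BP, Theorem 1.1 and §2]. Under $\mathbb P_q$, the variables $e_j=\#\{i<j:\sigma(i)>\sigma(j)\}$ are independent, with $\mathbb P(e_j=k)\propto q^k$ for $0\le k<j$. The patterns on disjoint intervals of positions are independent Mallows permutations. Reversal replaces $q$ by $1/q$. For $q<1$,
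$$\mathbb P_q(|\sigma(i)-i|\ge r)\le2q^r.\tag{1}$$

Suppose $|\varepsilon|\le1$ and $j\ge2$. Then $e_j$ has variance of order $\min(j,1/|\varepsilon|)^2$, and third absolute central moment $O(\min(j,1/|\varepsilon|)^3)$. Hence
$$\Sigma^2:=\operatorname{Var}_q\mathrm{inv}\asymp n\min(n,1/|\varepsilon|)^2 .$$
Taylor expansion of the log-Laplace transform gives $\mathbb E_qe^{z(\mathrm{inv}-\mathbb E\,\mathrm{inv})/\Sigma}\to e^{z^2/2}$.

Sums of such independent variables are log-concave. So whenever they satisfy Lyapunov's condition, they also satisfy the local central limit theorem [Be]. In particular, if $\mathbb E_q\mathrm{inv}=m$, then
$$\mathbb P_q(\mathrm{inv}=m)\sim(2\pi\Sigma^2)^{-1/2}\ge cn^{-3/2}.\tag{2}$$
Thus events that hold w.o.p. under $\mathbb P_q$ hold w.o.p. for $\sigma_{n,m}$.

**Chains.** For a point $(a,b)$ put $t=(a+b)/2$ and $u=(b-a)/2$. Given a large parameter $\lambda$, put $x=\lambda^{1/3}u$. A *path* is a 1-Lipschitz function $u(t)$, also written $x(t)$. Increasing chains are the point sets that lie on paths.

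For a point set $S$, let $L(S)$ be the size of its longest chain. Let $L(p,p')$ be the largest number of its points on a path from $p$ to $p'$, not counting $p$. Put $d(p,p')=\sqrt{\Delta t^2-\Delta u^2}=\sqrt{\Delta a\,\Delta b}$. The *weight* of a path is
$$\lambda^{-1/3}\big(\#\{\text{points on the path}\}-2\lambda\Delta t\big).$$
Let $\mathcal L_S(x,s;y,t)$ be the largest weight of a path from $x$ at time $s$ to $y$ at time $t$.

We often use the *thinning bound*: deleting points independently with probability $p$ decreases $L$ by at most a $\mathrm{Binomial}(L,p)$ variable. Poisson processes with different intensities are always coupled monotonically, by thinning.

For a Poisson process $\Pi$ of intensity $\lambda^2\,da\,db$, Dauvergne and Virág [DV, Theorem 1.7] prove that $\mathcal L_\Pi\Rightarrow\mathcal L$, uniformly on compact subsets of $\{s<t\}$. Their exponential moment bound and scaling give
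$$\mathbb P\big(|L(p,p')-2\lambda d|>z(1+\lambda d)^{1/3}\big)\le Ce^{-cz}.\tag{3}$$

**The landscape** [DOV]. The function $\mathcal L$ is continuous and is independent over disjoint time intervals. It satisfies $\mathcal L(p;p')=\max_y[\mathcal L(p;y,r)+\mathcal L(y,r;p')]$ at each intermediate time $r$. A geodesic attains $\chi_0$. The variable
$$\mathcal K(x,s;y,t)=\mathcal L(x,s;y,t)+\frac{(x-y)^2}{t-s}$$
has the law of $(t-s)^{1/3}\chi_0$. Set $\mathcal K=0$ when $s=t$. For times in $[0,1]$, [DOV, Corollary 10.7] gives
$$|\mathcal K|\le\mathsf C\,(t-s)^{1/4}\log^2(2+|x|+|y|),\qquad\mathbb P(\mathsf C>z)\le Ce^{-cz^{3/2}}.\tag{4}$$
Use (4) for $t-s=O(z^{-10})$, and the modulus of continuity [DOV, Proposition 10.5] for larger gaps. This gives an absolute constant $C_0$ with the following property.

**(M)** For large $z$, outside an event of probability $e^{-z}$, moving the arguments of $\mathcal K$ by at most $z^{-C_0}$ within $|x|,|y|\le z$ changes $\mathcal K$ by at most $1/z$.

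## 3. The Poisson sandwich

Let $w(u)=1/\cosh(\sqrt\theta\,u)$ and $\nu_{\lambda,\theta}=\lambda^2w(u)^2\,da\,db$. Let $\nu$ be the restriction of $\nu_{N,\theta}$ to $[0,1]^2$. This is Starr's limiting density [S] in different coordinates, and we use his mean-field point of view. The quadrant counts below also appear in [SW].

**Proposition 1.** *There are absolute constants for which the following holds. Let $z\ge\log n$, and suppose $\eta=C(1+|\beta|)z/\sqrt n\le\frac12$. One can couple a point set $S$, whose pattern has law $\mathbb P_q$, with Poisson processes $\Pi^-\subset\Pi\subset\Pi^+$ of intensities $(1-\eta)\nu$, $\nu$, $(1+\eta)\nu$, so that with probability at least $1-Ce^{-cz^2}$:*

* *$\Pi^-\subset S\subset\Pi^+$;*
* *every rectangle $R$ contains $\nu(R)+O(z\sqrt n)$ points of $S$.*

*Proof.* For $\beta=0$, take $n$ independent uniform points. Assume $\beta\ne0$.

*Step 1: two identities.* Let $g(a)=\log\cosh(\sqrt\theta\,a/2)$. Then $\nu$ has density $g''(b-a)/\varepsilon$ and total mass $2g(1)/\varepsilon=n$. The masses of the four quadrants at $(a,b)$ are given by
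$$\begin{aligned}
\varepsilon\,\mathrm{SW}&=g(a)+g(b)-g(b-a),\\
\varepsilon\,\mathrm{NE}&=g(1-a)+g(1-b)-g(b-a),\\
\varepsilon\,\mathrm{NW}&=g(1)+g(b-a)-g(1-a)-g(b),\\
\varepsilon\,\mathrm{SE}&=g(1)+g(b-a)-g(a)-g(1-b).
\end{aligned}$$
Both marginals of $\nu$ have density $\mu(a)\propto e^{-g(a)-g(1-a)}$. Therefore
$$\frac{d\nu}{da\,db}\propto\mu(a)\mu(b)\,q^{\mathrm{NW}+\mathrm{SE}}.\tag{5}$$
Also
$$(q^{-\mathrm{NW}}-1)(q^{-\mathrm{SE}}-1)=(1-q^{\mathrm{SW}})(1-q^{\mathrm{NE}}),\tag{6}$$
since both sides equal the product of $\tanh(\sqrt\theta\,v/2)$ over $v=a,b,1-a,1-b$.

*Step 2: concentration.* Define quantiles $a_i$ by $\int_0^{a_i}\mu=i$. Fix $0<i,j<n$ and let $H=\#\{k\le i:\sigma(k)\le j\}$. Summing over the positions of the values at most $j$ gives
$$\mathbb P_q(H=h)\propto q^{(i-h)(j-h)}\binom ih_q\binom{n-i}{j-h}_q.$$
So $\mathbb P(H=h+1)/\mathbb P(H=h)=qA(h)/B(h+1)$, where
$$A(h)=(q^{h-i}-1)(q^{h-j}-1),\qquad B(h)=(1-q^h)(1-q^{n-i-j+h}).$$
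On the real interval spanned by the values of $H$, the function $A$ decreases and $B$ increases. Moreover $(\log A/B)'\le-1/n$: use the first factor of $A$ if $q<1$, and the first factor of $B$ if $q>1$.

By (6), $A=B$ at $h_*=\mathrm{SW}(a_i,a_j)$. So the ratio is at most $qe^{-(h-h_*)/n}$ for $h\ge h_*$, and at least $qe^{(h_*-h-1)/n}$ for $h+1\le h_*$. Since $|\beta|\le\sqrt n$, we get $\mathbb P(|H-h_*|>z\sqrt n)\le Ce^{-cz^2}$. Here and below, powers of $n$ are absorbed because $z\ge\log n$.

Take two independent samples of size $n$ from $\mu/n$, sort them, and pair them according to $\sigma$. Call the resulting set $S$. A union bound over $i,j$ and the Dvoretzky–Kiefer–Wolfowitz inequality give the claim about rectangles.

*Step 3: coupling.* List $S$ in random order as $Z_1,\dots,Z_n$. Given the other points, $Z_k$ has density proportional to $\mu(a)\mu(b)q^{D(a,b)}$. Here $D(a,b)$ counts the other points northwest or southeast of $(a,b)$.

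By (5) and Step 2, this density is within a factor $1\pm\eta/3$ of $\nu/n$, outside an event of probability $Ce^{-cz^2}$ determined by the other points. Replace the density by $\nu/n$ on that event, and take its conditional expectation given $Z_1,\dots,Z_{k-1}$. This gives transition densities $f_k$ that are always within a factor $1\pm\eta/3$ of $\nu/n$. The sequence they generate is within total variation distance $Cne^{-cz^2}$ of $(Z_k)$.

Generate that sequence by rejection sampling. Take a Poisson process of triples (point, mark, clock), with intensity $(\nu/n)\otimes\mathrm{Leb}_{[0,2]}\otimes\mathrm{Leb}_{[0,\infty)}$. Scan it in clock order. When seeking the $k$th point, accept the first triple whose mark is at most the density ratio $nf_k/\nu$.

The waiting times are independent standard exponentials. So the scan ends at clock time $n(1\pm\eta/3)$, except with probability $Ce^{-cz^2}$. Let $\Pi^\pm$ consist of the points with mark at most $\sqrt{1\pm\eta}$ and clock at most $n\sqrt{1\pm\eta}$. Define $\Pi$ in the same way with $\eta=0$. ∎

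Suppose $-C\le\beta\le n^{1/4}$, so that $N\asymp\sqrt{n(1+|\beta|)}$. Take $z=\log n$. The thinning bound and (3) give
$$\|\mathrm{LIS}-L(\Pi)\|_2=O\big((1+|\beta|)^{3/2}\log n\big).\tag{7}$$

## 4. Path estimates

Estimates like the next one go back to [BSS].

**Lemma 2.** *Take a homogeneous process of intensity $\lambda^2$, and put $E(p,p')=\lambda^{-1/3}(L(p,p')-2\lambda d(p,p'))$. For $1\le M=O(\lambda^{1/3})$, let $\Xi(M)=\sup|E|$ over ordered pairs in $\{0\le t\le3,\ |x|\le M\}$. Then $\mathbb P(\Xi(M)>z)\le CM^Ce^{-cz}$.*

*Proof.* Rounding $a$ and $b$ inwards or outwards to multiples of $\lambda^{-2}$ changes $\lambda d$ by $O(1)$. So (3) and a union bound over $\lambda^C$ pairs settle the case $M\ge\lambda^{1/20}$. They also handle all pairs with $\Delta t\le\lambda^{-1/20}$.

The remaining pairs have slope $v=\Delta x/\Delta t=O(\lambda^{1/10})$. For such slopes,
$$2\lambda^{2/3}(d-\Delta t)=-v^2\Delta t+O(\Delta t).$$
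For a polygon from $p$ to $p'$ with edge slopes $v_i$, we have $\sum v_i^2\Delta t_i=v^2\Delta t+\sum(v_i-v)^2\Delta t_i$. If all $v_i=v+O(1)$, superadditivity therefore gives
$$E(p,p')\ge\sum_{\text{edges}}E-C.\tag{8}$$

For $1\le2^k\le C\lambda^{2/3}$, let $G_k$ be the grid $t,x\in2^{-k}\mathbb Z$ in $\{-4\le t\le7,\ |x|\le5M\}$. Take $z\ge C$. By (3), outside an event of probability $CM^2e^{-cz}$, we have $|E|\le z(k+1)2^{-k/3}$ for all $k$ and all ordered pairs in $G_k$ with time gap at most $100\cdot2^{-k}$.

On the segment $pp'$, mark the points at time distance $2^{-j}\Delta t$ from either end, for $j=1,2,\dots$, until this distance is of order $\lambda^{-2/3}$. For each mark, choose $k$ with $2^{-k}$ between $1/32$ and $1/16$ of its distance. Slide the mark along the segment to the nearest time in $2^{-k}\mathbb Z$, and then round its $x$-coordinate into $G_k$.

The resulting polygon has slopes $v+O(1)$ and uses each scale $O(1)$ times. Its two end edges trivially have $E\ge-C$. So (8) gives $E(p,p')\ge-Cz$.

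For the upper bound, extend the segment at both ends by a time between $\Delta t/2$ and $\Delta t$. Round the new ends in the same way to $o,o'\in G_k$, where $\Delta t/32\le2^{-k}\le\Delta t/16$. The lower bound just proved applies to $(o,p)$ and $(p',o')$. Hence
$$E(p,p')\le E(o,o')-E(o,p)-E(p',o')+C\le Cz.\qquad∎$$

Call a point set $S$ *$\xi$-regular* on the time interval $I=[s,t]$ if the following hold.

* **(U)** Every path over $I$ has weight at most $\xi-c\min(\|x\|_\infty^2,\lambda^{2/3})$.
* **(D)** $\mathcal L_S(x,s;y,t)\ge-\xi-C(x^2+y^2)$ whenever $|x|,|y|\le\lambda^{1/6}$.

**Lemma 3.** *Let $\Pi$ be Poisson with intensity $\nu_{\lambda,\theta}$. In each case below, $\Pi$ is $\xi$-regular for a random $\xi\ge0$ all of whose moments are bounded uniformly in large $\lambda$.*

1. *$\theta$ lies in a compact subset of $(-\pi^2,\infty)$, $I=[0,1]$, and only paths from $0$ to $0$ are considered.*
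2. *$\theta=1$ and $\frac12\le|I|\le3$.*

We always take $\xi$ minimal, so it depends only on the points with times in $I$.

*Proof.* In case 1 only $|u|\le\frac12$ matters, so we make $w$ constant beyond that range. Fix a large constant $h_0$. On $[-4h_0,4h_0]$, the function $w$ lies between two positive constants, and $|w'(u)|\le C|u|$.

*Step 1: a deterministic inequality.* For admissible paths with $\|u\|_\infty\le2h_0$, we claim that
$$J(u):=\int_Iw(u)\sqrt{1-u'^2}\,dt\le|I|-c_1\Big(\|u\|_\infty^2+\int_Iu'^2\Big).\tag{9}$$
In case 2 the integrand is at most $1-c(u^2+u'^2)$, and $\|u\|_\infty^2\le C\int(u^2+u'^2)$. This gives (9).

In case 1 we have $J\le|I|+C\|u\|_\infty^2-\frac12\int u'^2$. By taking a convex combination, it suffices to prove $J\le|I|-c\|u\|_\infty^2$. By monotonicity in $\theta$ and scaling, we may take $w=\sec$ and $I=[0,T_0]$ with $T_0<\pi$.

The function $\tau(t,u)=\arccos(\cos t/\cos u)$ satisfies $\tau_t>0$ and $\tau_t^2-\tau_u^2=\sec^2u$. Hence $\frac d{dt}\tau(t,u(t))\ge\sec u\sqrt{1-u'^2}$. Apply this from both ends of $I$. For each $t$ we get $J\le f(\sec u(t))$, where
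$$f(r)=\arccos(r\cos t)+\arccos(r\cos(T_0-t)).$$
Call the two summands $\tau_1,\tau_2$. As long as $f<\pi$,
$$rf'(r)=-\cot\tau_1-\cot\tau_2\le-2\cot(f/2).$$
Since $f(1)=T_0$ and $\log\sec u\ge u^2/2$, it follows that $J\le T_0-\cot(T_0/2)\,u(t)^2$. This proves (9).

*Step 2: good scales.* Fix a small $\delta$ with $1/\delta\in\mathbb N$. Consider $M=1,2,4,\dots$ with $h=M\lambda^{-1/3}\le2h_0$. For $|j|\le1/\delta$, let $w_j$ be the maximum of $w$ within distance $\delta h$ of $j\delta h$. Let $w_-=\min_{[-h,h]}w$.

Call $M$ *good* if, for each of these values $\omega$, the homogeneous process of intensity $(\lambda\omega)^2$ satisfies $|L-2\lambda\omega d|\le\delta^2\lambda h^2$ for all ordered pairs in $\{t\in I,\ |u|\le h\}$. By Lemma 2, $M$ is bad with probability at most $Ce^{-cM^2}$. Let $M_*$ be twice the largest bad $M$, or $1$ if there is none. For now assume $M_*\le\lambda^{1/6}$.

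*Step 3: (U).* Take a path with $\|u\|_\infty\le h_0$. Let $M$ be the least dyadic number that is at least $\max(M_*,\|x\|_\infty)$. Mark the path's first visit to a level in $\delta h\mathbb Z$, and then each visit to a level different from the last one visited. Let $\hat u$ be the polygon through the marks and the two endpoints.

If there are $k$ pieces between marks, then $k\delta h\le\int|\hat u'|$. Each piece stays within $\delta h$ of a level $j\delta h$. There $\Pi$ is contained in the process of intensity $(\lambda w_j)^2$, and $w_j\le w(\hat u)+C\delta h^2$. So the number of points on the path is at most
$$2\lambda J(\hat u)+C\delta\lambda h^2+(k+2)\delta^2\lambda h^2\le2\lambda J(\hat u)+C\delta\lambda\Big(h^2+\int\hat u'^2\Big).$$
Now use (9) and $\|u-\hat u\|_\infty\le2\delta h$. For small $\delta$, the weight is at most $CM_*^2-c_1\|x\|_\infty^2$.

Paths with $\|u\|_\infty>h_0$ occur only in case 2. Such a path lies in $\{j\le|u|\le j+4\}$ for some integer $j\ge h_0-4$. The expected number of $k$-point chains in this region is at most $(C\lambda^2e^{-2j})^k/k!^2$. Take $k=\lceil\lambda/2\rceil$ and sum over $j$. If $h_0$ is large, then with probability at least $1-e^{-\lambda}$ all these paths have weight at most $-\lambda^{2/3}/2$.

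*Step 4: (D).* Let $p,p'$ be the endpoints, and let $M$ be the least dyadic number that is at least $\max(M_*,10|x|,10|y|)$. Any intermediate point $o$ with $|u|=h$ satisfies $d(p,o)+d(o,p')\le d(p,p')-h^2/3$. Since $M$ is good and $\delta$ is small, an optimal path for intensity $(\lambda w_-)^2$ stays in $|u|<h$. Its points therefore belong to $\Pi$, and its weight is at least $-CM^2$.

So $\xi=CM_*^2$ works outside an event of probability $Ce^{-c\lambda^{1/3}}$. On that event, take $\xi$ to be $C\lambda$ plus the total number of accessible points. ∎

## 5. The scaling limit

The key fact is that changing the intensity by a factor $1+O(\lambda^{-2/3})$ adds a deterministic drift to the landscape and no new randomness.

**Lemma 4.** *Let $\Pi_\zeta$ be homogeneous with intensity $(\lambda+\zeta\lambda^{1/3}/2)^2$. Jointly for all rational $\zeta$, we have $\mathcal L_{\Pi_\zeta}\Rightarrow\mathcal L+\zeta(t-s)$, with the same $\mathcal L$.*

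*Proof.* Each marginal converges by [DV]. Fix $\zeta<\zeta'$ and put $\rho=\zeta'-\zeta$. Let $\mathcal L,\mathcal L'$ be the two landscapes in a subsequential joint limit. The pair is independent over disjoint time intervals.

The thinning probability is $(\rho+o(1))\lambda^{-2/3}$. So the thinning bound gives $0\le\mathcal L'-\mathcal L+\rho(t-s)\le2\rho(t-s)$, that is,
$$|\mathcal L'-\mathcal L|\le\rho(t-s).$$

Fix endpoints $p,p'$, say at times $0$ and $1$. Put $H_0=\mathcal L(p;p')$, $H_1=\mathcal L'(p;p')$, and for $0<r<1$,
$$H_r=\sup_y\,[\mathcal L'(p;y,r)+\mathcal L(y,r;p')].$$
Let $\mathcal G_i$ be generated by both landscapes before time $(i-1)/k$ and after time $i/k$.

By the composition law, $H_{(i-1)/k}$ and $H_{i/k}$ are given by the same formula, with $\mathcal L$ or $\mathcal L'$ respectively on the middle interval. Both middle pieces have the same law and are independent of $\mathcal G_i$. So the difference has conditional mean zero given $\mathcal G_i$. Its absolute value is at most $\rho/k$. For $D=H_1-H_0$ this gives
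$$\mathbb ED^2=\sum_{i=1}^k\mathbb E\big[(H_{i/k}-H_{(i-1)/k})(D-\mathbb E[D|\mathcal G_i])\big]\le\frac\rho k\sum_{i=1}^k\mathbb E\big|D-\mathbb E[D|\mathcal G_i]\big|.$$

Fix $r\in(0,1)$ and take $i=\lceil rk\rceil$. By continuity, the $\mathcal G_i$-measurable variable
$$\max_{|y|\le M}\big[\mathcal L(p;y,\tfrac{i-1}k)+\mathcal L(y,\tfrac ik;p')\big]$$
tends to $H_0$ as $k\to\infty$ and then $M\to\infty$. The same holds for $\mathcal L'$ and $H_1$. Since $D$ is bounded, $\mathbb E|D-\mathbb E[D|\mathcal G_i]|\to0$. Dominated convergence in $r$ gives $D=0$. By continuity, $\mathcal L=\mathcal L'$. ∎

**Proposition 5.** *Let $\Pi$ have intensity $\nu_{\lambda,\theta_\lambda}$, where $\lambda\to\infty$ and $\theta_\lambda\to\theta>-\pi^2$. Then $W_\lambda=\mathcal L_\Pi(0,0;0,1)$ converges to $\chi_\theta$ in law and with all moments.*

*Proof.* Pass to a subsequence and use Skorokhod's representation. We may then assume that Lemma 4 holds almost surely. We may also assume that $\xi$ from Lemma 3, and each $\Xi(M)$ for each $\Pi_\zeta$ ($M\in\mathbb N$, $\zeta\in\mathbb Q$), stays bounded. So for $|x|,|y|\le M$,
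$$\mathcal L_{\Pi_\zeta}(x,s;y,t)\le B-\frac{(x-y)^2}{t-s},\tag{10}$$
with a random $B=B(\zeta,M)$ that does not depend on $\lambda$. For fixed endpoints and large $\lambda$, the reverse bound holds with $-B$ in place of $B$.

Locally uniformly in $x$, we have $\lambda w=\lambda-(\theta x^2+o(1))\lambda^{1/3}/2$. So $\Pi\subset\Pi_\zeta$ eventually on any compact range of $x$ where $\zeta>-\theta x^2$. The opposite inclusion holds where $\zeta<-\theta x^2$.

*Upper bound.* By Lemma 3, optimal paths $x_\lambda$ are uniformly bounded and have weight at least $-\xi$. Dominate $\Pi$ by a single $\Pi_\zeta$ on their range, and cut them at two times. Then (10) gives $|x_\lambda(t)-x_\lambda(s)|^2\le(3B+\xi)|t-s|$.

Choose a subsequence that realises $\limsup W_\lambda$ and along which $x_\lambda\to\gamma$ uniformly. For every partition, domination on each piece gives
$$\limsup W_\lambda\le\sum_i\Big[\mathcal L(\gamma(t_{i-1}),t_{i-1};\gamma(t_i),t_i)+\Delta t_i\max_{[t_{i-1},t_i]}(-\theta\gamma^2)\Big].$$
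Refining the partition gives $\limsup W_\lambda\le\chi_\theta$.

*Lower bound.* Fix a continuous $\gamma$ with zero endpoints and a small rational $\delta$. Take a partition on whose pieces $\gamma$ varies by less than $\delta$. Let $\zeta_i$ be the largest multiple of $\delta$ that is strictly below $-\theta x^2$ throughout $|x-\gamma(t_i)|\le2\delta$. These values lie in a finite set that does not depend on the partition, so one $B$ serves for all of them.

By (10), a $\Pi_{\zeta_i}$-path across the $i$th piece that reaches distance $\delta$ from the chord has weight at most $2B-(\Delta x_i)^2/\Delta t_i-4\delta^2/\Delta t_i$. If the mesh is below $\delta^2/B$, such a path is not optimal. So the optimal paths use only points of $\Pi$. Concatenating them gives
$$\liminf W_\lambda\ge|\gamma|_{\mathcal L}+\sum_i\zeta_i\Delta t_i.$$
Let $\delta\to0$ and take the supremum over $\gamma$. Moments converge by Lemma 3. ∎

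Proposition 5 and (7) prove the convergence in Theorem A for $\mathbb P_q$.

**Proposition 6.** *Let $\bar F(z)=\mathbb P(\chi_0>z)$. For $\theta>-\pi^2$, $\eta>0$ and all large $z$,*
$$\bar F(z+\eta)\le\mathbb P(\chi_\theta>z)\le\bar F(z-\eta).$$
*If $\theta\ne0$, then $\chi_\theta$ is not distributed as an affine function of $\chi_0$.*

*Proof.* Recall that $\bar F(z)\asymp z^{-3/2}e^{-\frac43z^{3/2}}$. Let $V_k(z)$ be the supremum of $\sum_{i=1}^k\mathcal K(x_{i-1},t_{i-1};x_i,t_i)$ over $0=t_0\le\dots\le t_k=1$ and $|x_i|\le z^2$. For fixed arguments, this sum has the law of $\sum_i\mathcal L(0,t_{i-1};0,t_i)$, which is at most $\chi_0$. By (M) and a union bound over a net of polynomial size,
$$\mathbb P(V_k(z)>z)=o(\bar F(z-\eta))\quad\text{for all fixed }k\text{ and }\eta>0.\tag{11}$$

Suppose $\theta<0$, so that $\chi_\theta\ge\chi_0$. Given $\gamma$, averaging yields $r\in(0,1)$ with $\int\gamma^2\le\frac1k\sum_{i=0}^{k-1}\gamma(\frac{i+r}k)^2$. Let $f$ interpolate these values linearly, with $f(0)=f(1)=0$. By Wirtinger's inequality, the Riemann sum is at most
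$$\int f^2+\frac1k\int|(f^2)'|\le\Big(\frac1{\pi^2}+\frac1k\Big)\int f'^2.$$
For a large fixed $k$, it follows that $|\gamma|_{\mathcal L}-\theta\int\gamma^2\le\sum\mathcal K-c\int f'^2$. By (4), outside an event of probability $e^{-z^2}$, this is negative whenever $\|f\|_\infty>z^2$. Now (11) gives the upper tail bound.

Suppose $\theta>0$, so that $\chi_\theta\le\chi_0$. Put $\delta^2=\eta/(2\theta)$. If the geodesic stays in $[-\delta,\delta]$, then $\chi_\theta\ge\chi_0-\eta/2$. Otherwise $\chi_0\le V_2(z)-4\delta^2$ for large $z$. By (11), the second case has vanishing conditional probability given $\chi_0>z+\eta/2$. This gives the lower tail bound.

The left tail of $\chi_0$ decays like $e^{-c|z|^3}$. So the tail bounds exclude every affine map except the identity. If $\chi_\theta$ and $\chi_0$ had the same law, they would be equal almost surely, because they are ordered.

For $\theta<0$ this forces the geodesic to vanish identically. For $\theta>0$ it gives paths with $|\gamma_j|_{\mathcal L}\to\chi_0$ and $\int\gamma_j^2\to0$. These are equicontinuous by (4), so $\gamma_j(\frac12)\to0$. In either case,
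$$\chi_0=\mathcal L(0,0;0,\tfrac12)+\mathcal L(0,\tfrac12;0,1).$$
Taking expectations gives $\mathbb E\chi_0=2^{2/3}\mathbb E\chi_0$. This is false, since $\mathbb E\chi_0<0$. ∎

## 6. The Gaussian regime

Now let $\varepsilon\to0$ and $\beta\to\infty$. Dilate the unit square by $T=\sqrt\theta=\beta+O(1)$. Then $\nu$ becomes $\nu_{\lambda,1}$ on $[0,T]^2$, where
$$\lambda=(4\varepsilon)^{-1/2},\qquad n=4\lambda^2\beta.$$
Write $Y_S(s,t)=\mathcal L_S(0,s;0,t)$.

**Lemma 7.** *Let $t_0<\dots<t_J$ have gaps in $[1,2]$, and let $S$ be $\xi_l$-regular on $[t_{l-1},t_l]$. For $0<k<J$ and $1\le K\le\lambda^{1/6}$,*
$$0\le Y_S(t_0,t_J)-Y_S(t_0,t_k)-Y_S(t_k,t_J)\le CK^2+\max_{i<k<j}\sum_{l=i+1}^j(2\xi_l-cK^2).$$

*Proof.* Take an optimal path. Let $i<k$ be the last index, and $j>k$ the first, at which $|x|\le K$. The path exceeds $K$ on all but at most two of the intervals between $t_i$ and $t_j$. By (U), its weight there is at most $\sum(\xi_l-cK^2)+2cK^2$.

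Reroute it through $x=0$ at the times $t_{i+1},\dots,t_{j-1}$. By (D), the new portion has weight at least $-\sum\xi_l-2CK^2$. ∎

We also use a dyadic argument familiar from the study of the range of a random walk [LG].

**Bisection bound.** Let $X(I)$ be indexed by intervals, with the families belonging to non-overlapping intervals independent. Suppose that for adjacent intervals of length at least $R$, the defect $X(I\cup I')-X(I)-X(I')$ has standard deviation at most $C|I\cup I'|^{0.45}$. If $I$ is cut into pieces $I_j$ with lengths in $[R,3R]$, then
$$\mathrm{sd}\Big(X(I)-\sum_jX(I_j)\Big)\le C|I|^{1/2}R^{-0.05}.\tag{12}$$
To see this, halve the list of pieces repeatedly. Defects within one generation are independent. A generation with lengths of order $2^iR$ therefore contributes at most $C(|I|/2^iR)^{1/2}(2^iR)^{0.45}$. Sum over $i$.

**Proposition 8.** *The limit $v^2=\lim_{\theta\to\infty}\theta^{-1/6}\operatorname{Var}\chi_\theta$ exists in $(0,\infty)$. Let $\Pi$ have intensity $\nu_{\lambda,1}$, and let $\lambda,T\to\infty$ in any manner. Then $Y=Y_\Pi(0,T)$ is asymptotically normal, and $\operatorname{Var}Y\sim v^2T$.*

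*Proof.* Take $K$ to be a large constant in Lemma 7. The variables $2\xi_l-cK^2$ are then independent, with means at most $-1$ and bounded moments. A sum of $j$ of them exceeds $z$ with probability at most $C_pj^{p/2}(j+z)^{-p}$, for every $p\ge2$. So the defects of $Y_\Pi$, for intervals of length at least $1$, are uniformly bounded in $L^2$.

Fix $R\ge1$. By scaling and Proposition 5, $Y_\Pi(0,R)\to R^{1/3}\chi_{R^2}$ in law and with all moments. Put $v_R^2=R^{-1/3}\operatorname{Var}\chi_{R^2}$. Cut $[0,T]$ into pieces of length $R$ and one last piece of length in $[R,2R]$. After centring and division by $\sqrt T$, the sum over the pieces converges to $\mathcal N(0,v_R^2)$, and its variance converges too.

By (12), this sum is within $CR^{-0.05}$ of $(Y-\mathbb EY)/\sqrt T$ in $L^2$. Hence $v_R$ is Cauchy as $R\to\infty$. Everything follows except $v>0$.

For that, let $\mathcal F_j$ be generated by the points with times in $[j-1,j]$, where $2\le j\le T-1$. Superadditivity and the bound on the mean defects give
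$$\mathbb E[Y|\mathcal F_j]-\mathbb EY\ge Y_\Pi(j-1,j)-C.$$
The $\mathcal F_j$ are independent, so $\operatorname{Var}Y\ge\sum_j\operatorname{Var}\mathbb E[Y|\mathcal F_j]$. Thus $v^2\ge\mathbb E(\chi_1-C)_+^2$, which is positive by Proposition 6. ∎

Call the parameters *short* if $\beta\le\lambda^{1/10}$, and *long* otherwise. By passing to subsequences, we may treat the two cases separately.

In the short case the error in (7) is $o(\lambda^{1/3})$. Since $v^2T\lambda^{2/3}\sim\kappa^2n\varepsilon^{2/3}$, this proves Theorem B for $\mathbb P_q$ in that case.

For the long case, let $\ell(i,j)$ be the LIS of the positions in $(i,j]$.

**Lemma 9.** *Suppose $\varepsilon k$ and $\varepsilon(n-k)$ are at least $\lambda^{1/20}$. Let $\Delta=\ell(0,k)+\ell(k,n)-\ell(0,n)$. There is a deterministic $\Delta_0\in[0,n]$ such that w.o.p. $|\Delta-\Delta_0|\le\lambda^{1/3}\beta^{0.45}$.*

*Proof.* Put $r=\lceil\varepsilon^{-1}\log^2n\rceil$. By (1), w.o.p. all displacements are less than $r$, both in $\sigma$ and in its patterns on all intervals. Discarding the positions in $(k-r,k+r]$ shows that $0\le\Delta\le2r$. This suffices if $\beta\ge\lambda^4$. So assume $\beta<\lambda^4$, in which case $\log n\asymp\log\lambda$.

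The quantiles now satisfy $e^{\varepsilon i}=\cosh\frac{a_i}2\cosh\frac T2/\cosh\frac{T-a_i}2$. Solving gives
$$a_i=\varepsilon i+\log(2-q^i)-\log(1-q^{n-i}/2)+O(q^n).\tag{13}$$
Let $S_\sigma=\{(a_i,a_{\sigma(i)})\}$.

*Claim.* On any given $I=[t,t']\subset[0,T]$ with length in $[1,2]$, the set $S_\sigma$ is w.o.p. $C\lambda^{0.01}$-regular. Here (D) is asserted only for endpoints in $[0,T]^2$ with $|x|,|y|\le\lambda^{1/7}$, which is all that Lemma 7 will use.

Let $(i_0,i_0+n']$ be the set of positions within $5r$ of $t/\varepsilon$. Let $\sigma'$ be the pattern there, and let $a'_i$ be its quantiles. By (13), $a_i=\varepsilon i_0+a'_{i-i_0}+O(q^r)$ for $i$ within $3r$ of $t/\varepsilon$. By the displacement bound, $\sigma(i)=i_0+\sigma'(i-i_0)$ for $i$ within $2r$ of $t/\varepsilon$. All other points of either permutation have times far from $I$.

Apply Proposition 1 to $\sigma'$ with $z=\log n$, and translate the resulting set $S'$ by $(\varepsilon i_0,\varepsilon i_0)$. The processes $\Pi^\pm$ have parameters $\lambda+O(\log^2n)$. The marginal density is at least $c\lambda^2$, so the coordinates of $S'$ are within $O(\lambda^{-1}\log^2n)$ of their quantiles.

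Hence, near $I$, the set $S_\sigma$ is the image of $S'$ under a map $(a,b)\mapsto(\phi(a),\psi(b))$. Here $\phi,\psi$ are increasing homeomorphisms that move points by at most $\lambda^{-0.9}$. Such a map and its inverse send paths to paths.

So (U) for $S_\sigma$ follows from (U) for $\Pi^+$, on $I$ lengthened by $\lambda^{-2/3}$ at both ends. Likewise (D) follows from (D) for $\Pi^-$, on $I$ shortened by the same amount. These changes of duration alter weights by $O(1)$. Lemma 3 and Markov's inequality for high moments now prove the claim.

Let $\ell^\square(i,j)$ be the LIS of the points of $\sigma$ in $(i,j]^2$. Apply Lemma 7, with $K^2$ a large multiple of $\lambda^{0.01}$, at the times $a_{k-r}$ and $a_{k+r}$. Use (U) and (D) on the $O(\log^2n)$ intervals between these times. Then w.o.p.
$$\ell(0,n)=\ell^\square(0,k-r)+\ell^\square(k+r,n)+2\lambda(a_{k+r}-a_{k-r})+O(\lambda^{1/3+0.02}).$$

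The pattern on the first $k$ positions has the same points as $\sigma$ in $(0,k-r]^2$. The same argument, applied to that pattern, shows that $\ell(0,k)-\ell^\square(0,k-r)$ is deterministic up to $O(\lambda^{1/3+0.02})$. Symmetrically, so is $\ell(k,n)-\ell^\square(k+r,n)$. Subtract, and note that $\beta^{0.45}\ge\lambda^{0.0225}$. ∎

In the long case, cut $[n]$ into intervals of sizes $n_j$ with $\varepsilon n_j\in[R,3R]$, where $R=\lambda^{1/10}/3$. Let $\ell_j$ be their LIS. Lemma 9 and (12) give
$$\mathrm{sd}\Big(\mathrm{LIS}-\sum_j\ell_j\Big)=o(\sqrt n\,\varepsilon^{1/3}).\tag{14}$$
The $\ell_j$ are independent and have short parameters. So each $\ell_j-\mathbb E\ell_j$ can be coupled to a centred normal variable of variance $\kappa^2n_j\varepsilon^{2/3}$, with relative $L^2$ error $o(1)$ uniformly in $j$. Summing independent copies of these couplings completes the proof of Theorem B for $\mathbb P_q$.

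## 7. Fixing the number of inversions

Here $\mathbb E_q\mathrm{inv}=m$. Put $G_n=(\mathrm{inv}-m)/\Sigma$.

**Lemma 10.** *Let $X_n$ be a statistic of $\sigma$. Suppose that:*

1. *for each fixed real $z$, $X_n\Rightarrow X$ under the Mallows measure with parameter $qe^{z/\Sigma}$;*
2. *under $\mathbb P_q$, $X_n$ agrees w.o.p. with a variable measurable for some σ-field $\mathcal G$, and w.o.p. the law of $\mathrm{inv}$ given $\mathcal G$ obeys a uniform local central limit theorem with variance at least $c\Sigma^2$.*

*Then $X_n(\sigma_{n,m})\Rightarrow X$. Condition 1 alone implies that $X_n$ and $G_n$ are asymptotically independent under $\mathbb P_q$.*

*Proof.* Let $f\ge0$ be bounded and continuous. Condition 1 gives $\mathbb E_q[f(X_n)e^{zG_n}]\to\mathbb Ef(X)\,e^{z^2/2}$. This proves the asymptotic independence.

Put $F(k)=\Sigma\,\mathbb E_q[f(X_n);\mathrm{inv}=k]$. Condition 2 gives $|F(k)-F(m)|\le C|k-m|/\Sigma+o(1)$. Average over $|k-m|\le\delta\Sigma$, and let $n\to\infty$ and then $\delta\to0$. This gives $F(m)\to\mathbb Ef(X)/\sqrt{2\pi}$. Divide by (2). ∎

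We apply this to LIS, normalised as in Theorems A and B.

**Condition 1.** We must show that the tilt changes the centring negligibly. In Theorem A, it changes $\beta$ by $O(n^{-1/2})$, and hence $N$ by $O(1)$.

In the short case, it changes $\lambda$ and $T$ by factors $1+O(n^{-1/2})$. By thinning, the change in $\lambda$ alters $\mathbb EL(\Pi)$ by $O(\sqrt T)$. The change in $T$ alters $2\lambda T$ by $O(\sqrt T)$. It alters $\mathbb EY_\Pi(0,T)$ by $O(1)$, as we see by cutting at time $T-2$. By (7), the total change in $\mathbb E\,\mathrm{LIS}$ is $o(\lambda^{1/3}\sqrt T)$.

In particular, LIS and inv are asymptotically independent in the short case. Their normalised second moments converge, so their correlation tends to $0$.

In the long case use (14). We have $\operatorname{Cov}(\ell_j,\mathrm{inv})=q\frac d{dq}\mathbb E_q\ell_j$. This is also the covariance of $\ell_j$ with the inversion number of its own block. By the short case it is $o(n_j\varepsilon^{-2/3})$, uniformly in $j$. Therefore
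$$q\frac d{dq}\mathbb E_q\mathrm{LIS}=\operatorname{Cov}_q(\mathrm{LIS},\mathrm{inv})=o(\sqrt n\,\varepsilon^{1/3}\,\Sigma).$$
This holds along every sequence in the Gaussian regime, so the mean value theorem gives Condition 1.

**Condition 2 in Theorem A and in the short case.** We choose boxes of positions and values, described in the quantile coordinates $a_i$.

* In Theorem A, take the single box $[0,\frac14]\times[\frac34,1]$.
* In the short case, take $[j,j+1)\times[j+3,j+4)$ for the integers $0\le j\le T-4$.

Let $\mathcal G$ record all points outside the boxes. It determines which positions and values each box uses. Rearranging the points within a box changes only the number of inversions internal to that box. So, given $\mathcal G$, the patterns in the boxes are independent Mallows permutations.

By Proposition 1, w.o.p. each box contains of order $n$ points in Theorem A, and of order $1/\varepsilon$ points in the short case. The conditional variance of inv is then of order $\Sigma^2$, and the local limit theorem applies.

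Finally, the boxes are at distance of order $1$ from the diagonal. Apply Lemma 3 to $\Pi^\pm$, summing over $O(T)$ time intervals in the short case. It shows that w.o.p. every chain meeting a box falls short of the optimum by at least $c\lambda$, where $\lambda=N$ in Theorem A. So w.o.p. LIS equals the LIS of the points outside the boxes. Lemma 10 now applies.

**The long case.** Fix $\delta\in(0,\frac12)$ and put $k=\lfloor(1-\delta)n\rfloor$. Write
$$\mathrm{LIS}=\ell(0,k)+\ell(k,n)-\Delta.$$
Centre each term at its $\mathbb P_q$-mean, and divide by $\kappa\sqrt n\,\varepsilon^{1/3}$. For $\sigma_{n,m}$, the three terms behave as follows.

* The first converges to $\mathcal N(0,1-\delta)$, by Lemma 10 with $\mathcal G$ generated by $e_1,\dots,e_k$.
* The second has mean square $O(\delta)$. Indeed, by (2) and the local limit theorem for $\sum_{j>n-k}e_j$, the pattern on the first $n-k$ positions has density at most $C$ relative to its Mallows law. Rotation by $180^\circ$ gives the same for the last $n-k$ positions.
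* The third tends to $0$ in probability, by Lemma 9 and (2).

Letting $\delta\to0$ completes the proofs of Theorems A and B. ∎

## 8. Decreasing subsequences

*Proof of Theorem C.* Fix a small $\delta$ and then a large $B$. Consider a window of $n'=\lceil B/\varepsilon\rceil+1$ consecutive positions. Its reversed pattern is Mallows with $\beta\to-B$. For that pattern,
$$2N\sqrt\varepsilon\to T_B:=2\arccos(e^{-B/2}),$$
and $T_B\uparrow\pi$ as $B\to\infty$.

Apply Proposition 1 with $z=(n')^{0.3}$. By Proposition 5, the medians of $L(\Pi^\pm)$ are asymptotic to $2N$. Talagrand's inequality for longest chains [T, §7.1] applies to Poisson processes by discretisation. It bounds the probability of a fixed relative deviation from the median by $Ce^{-cN}$.

So the LDS of the window is within $\delta/\sqrt\varepsilon$ of $T_B/\sqrt\varepsilon$, except with probability $Ce^{-c/\sqrt\varepsilon}$. Since $1/\sqrt\varepsilon\gg\log n$, this holds w.o.p. for all windows simultaneously. That proves the lower bound.

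Now take any nonempty decreasing subsequence. Let $k$ be least such that its terms at positions greater than $k$ have values at most $k$. By minimality, its terms at positions at most $k$ have values at least $k$.

Consider its terms at positions $i\le k-B/(2\varepsilon)$. The variables $f_i=\#\{j>i:\sigma(j)<\sigma(i)\}$ strictly decrease along these terms, and $f_i\ge\sigma(i)-i\ge k-i$. Under $\mathbb P_q$ the $f_i$ are independent. For these $i$ and for $h\ge k-i$,
$$\mathbb P_q(f_i=h)\le2\varepsilon q^h\le2\varepsilon\,q^{h/2}q^{(k-i)/2}.$$
So the probability that there are $l$ such terms is at most
$$\frac{(2\varepsilon)^l}{l!^2}\Big(\sum_{h\ge B/(2\varepsilon)}q^{h/2}\Big)^{2l}\le\Big(\frac{Ce^{-B/2}}{\varepsilon l^2}\Big)^l.$$
For $l=\lceil\delta/\sqrt\varepsilon\rceil$ and large $B$, this is at most $e^{-l}$.

By rotation, the same bound holds for positions beyond $k+B/(2\varepsilon)$. The remaining terms lie in one window. A union bound over $k$ gives $\sqrt\varepsilon\,\mathrm{LDS}\le\pi+3\delta$ w.o.p. Both bounds transfer to $\sigma_{n,m}$ by (2). ∎

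**Remark.** Estimate (2) also proves the conjecture of [BT] that a consecutive pattern of length $k$ is asymptotically almost surely present throughout the range between its two thresholds. Their Theorem 1 covers the part of that range where $\min(m,\binom n2-m)\le n$. Otherwise $\frac12\le q\le2$. Then each of $\lfloor n/k\rfloor$ independent blocks shows the pattern with probability at least $c_k>0$. So $\sigma_{n,m}$ avoids the pattern with probability at most $Cn^{3/2}e^{-cn}$.
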